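\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{The entropy conjecture fails for expansive homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct expansive homeomorphisms of a closed manifold whose entropy stays fixed while the spectral radius of their action on homology tends to infinity. Neither these homeomorphisms nor their suspension flows have a $C^1$ model. The same construction gives expansive $C^\infty$ diffeomorphisms whose entropy exceeds the growth rate of their periodic orbits.
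\end{abstract}

\maketitle

\section{Introduction}

Since the work of Utz \cite{Ut}, expansivity has served as a topological substitute for hyperbolicity. One of its basic effects is to turn the topology of the phase space into entropy. Fathi \cite{Fa} showed that an expansive homeomorphism of a compact space of positive dimension has positive entropy, and Kato \cite{Ka} obtained the same conclusion for continuum-wise expansive homeomorphisms. On closed surfaces the analogy with hyperbolic dynamics is complete. By Lewowicz \cite{Le} and Hiraide \cite{Hi}, an expansive homeomorphism is conjugate to an Anosov or pseudo-Anosov map. Hence it has a smooth model \cite{GK}, and its entropy is the growth rate of its periodic orbits.

The theory for flows was started by Bowen and Walters \cite{BW} and continued by Keynes and Sears \cite{KS}. Arbieto, Cordeiro and Pacifico \cite{ACP} proved that continuum-wise expansive flows have positive entropy on every compact metric space of dimension greater than one.

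These results lead to the question of how much entropy the topology forces. For a map $f$ of a closed manifold, the classical candidate is the bound in Shub's entropy conjecture \cite{Sh},
\begin{equation}\label{e.shub}
h(f)\ \geq\ \log \spr(f),
\end{equation}
where $h(f)$ is the topological entropy and $\spr(f)$ is the spectral radius of $f_*$ on real homology. It holds for all homeomorphisms in dimension at most three \cite{Man} and for all $C^\infty$ maps \cite{Yo}. It holds for Axiom A diffeomorphisms without cycles \cite{SW,RS}, and therefore for $C^1$-robustly expansive diffeomorphisms \cite{Ma}. Liao, Viana and Yang \cite{LVY} proved it away from homoclinic tangencies, by establishing a robust form of entropy-expansiveness. It fails for a homeomorphism found by Pugh \cite{Pu} and for a recently announced non-invertible $C^1$ map \cite{OA}. Both of these maps have zero entropy, which is precisely what expansivity excludes.

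We show here that expansivity does not imply \eqref{e.shub}, nor any other lower bound for $h(f)$ that tends to infinity with $\spr(f)$.

We first fix the terminology. Manifolds are smooth, and homology has real coefficients. The spaces on which the theorems are stated are connected.

\begin{defi}
A homeomorphism $f$ of a compact metric space is \emph{expansive} if there is $\delta>0$ such that $\dist(f^jx,f^jx')\leq\delta$ for all $j\in\ZZ$ implies $x=x'$. A flow $X^t$ is \emph{expansive} \cite{BW} if for each $\epsilon>0$ there is $\delta>0$ with the following property. If $\dist(X^t(x),X^{s(t)}(x'))<\delta$ for all $t$ and some continuous $s$ with $s(0)=0$, then $x'\in X^{(-\epsilon,\epsilon)}(x)$.
\end{defi}

Put $\lambda=(3+\sqrt5)/2$. The constant $h_n$ below depends only on $n$. It is the entropy of the attractor of Lemma \ref{l.DA}.

\begin{maintheorem}\label{t.A}
For every odd $n\geq 11$ there is a closed $n$-manifold $M$ carrying expansive homeomorphisms $f_k$, $k\geq1$, with the following properties.
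\begin{enumerate}
\item $h(f_k)=h_n$ and $\spr(f_k)\geq\lambda^k$.
\item $f_k$ is a $C^\infty$ diffeomorphism outside two fixed points, but it is not topologically conjugate to a $C^1$ diffeomorphism of any manifold.
\item The suspension of $f_k$ is an expansive flow without fixed points, of entropy $h_n$, which is not orbit equivalent to any $C^1$ flow.
\end{enumerate}
\end{maintheorem}

The same construction shows that periodic orbits do not determine the entropy either, even in the smooth category.

\begin{maintheorem}\label{t.B}
For every odd $n\geq9$ there is a closed $n$-manifold $M'$ with the following property. For every subshift over a finite alphabet, $M'$ carries an expansive $C^\infty$ diffeomorphism whose invariant measures are all supported on the union of four disjoint compact invariant sets. Two of these sets have entropy $h_n$, and the other two are conjugate to the subshift.

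In particular, for every $h>h_n$ there is an expansive $C^\infty$ diffeomorphism of $M'$ with entropy $h$, whose periodic points grow at exponential rate at most $h_n$, and which has no ergodic measure with entropy in $(h_n,h)$.
\end{maintheorem}

\begin{remark}
Taking the product with a hyperbolic automorphism of $\TT^3$ gives item (1) of Theorem \ref{t.A}, with another constant, in every even dimension $n\geq14$. Our examples have wandering points. We do not decide whether \eqref{e.shub} holds for transitive expansive homeomorphisms, or for expansive $C^1$ diffeomorphisms.
\end{remark}

Several ingredients come from earlier work. The idea of hiding a homological eigenvalue at a cone point is Pugh's \cite{Pu}. Gluing a derived-from-Anosov attractor to a repeller in order to obtain an expansive map is due to Franks and Robinson \cite{FR}. The gluing map is found by Gromov's convex integration \cite{Gr}. Theorem \ref{t.B} uses the familiar device of a drift that vanishes only on a prescribed invariant set. Non-expansive diffeomorphisms with an isolated invariant set and a gap in the entropies of their ergodic measures were recently constructed by Lin and Tian \cite{LT}.

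In Section \ref{s.blocks} we build attracting blocks that preserve a line field. Section \ref{s.susp} identifies their orbit spaces with a suspension manifold, and Section \ref{s.pairs} puts the two line fields in good position there. In Section \ref{s.glue} we glue the blocks and prove a relative form of expansivity. Section \ref{s.entropy} contains the proofs of Theorems \ref{t.A} and \ref{t.B}.

\section{Basic properties of the attracting blocks}\label{s.blocks}

We begin with Smale's derived-from-Anosov map \cite{Sm}. We include a proof because we need a specific normal form.

\begin{lemma}\label{l.DA}
For $n\geq3$ there are a $C^\infty$ diffeomorphism $g$ of a flat torus $\TT^n$, a constant unit vector field $e$ which $Dg$ maps to positive multiples of itself, and an open invariant set $W$ with complement $\Lambda$, such that:
\begin{enumerate}
\item[(a)] $W$ has global coordinates $(z,t)\in\RR^{n-1}\times\RR$ in which $\partial_t$ is a positive multiple of $e$ and $g$ is the time-one map of the field $(Bz,\,t\log2)$. Here $B$ is linear and $\langle Bz,z\rangle>0$ for $z\neq0$.
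\item[(b)] For small $\delta$, if $\dist(g^jx,g^jx')\leq\delta$ for all $j\geq0$, then $x'=x+se$ with $|s|\leq\delta$.
\item[(c)] $g|\Lambda$ is expansive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be a hyperbolic automorphism with one-dimensional stable space $\RR e$, for instance the inverse of the companion matrix of the Pisot polynomial $x^n-x^{n-1}-\dots-1$. After squaring, $Le=\theta e$ with $0<\theta<1$, and $L=\exp B$ on the unstable space $E^u$. Choose an inner product with $e$ a unit vector orthogonal to $E^u$ and with $\langle Bz,z\rangle>0$ on $E^u\setminus\{0\}$. Use linear coordinates $(z,t)\in E^u\times\RR$ near $0$.

Let $a(z)\in[0,1]$ be a non-increasing function of $|z|$ with small support, equal to $1$ near $0$. Let $b(t)\in[0,2-\theta]$ be even, with small support, equal to $2-\theta$ near $0$, and such that $-\theta<tb'(t)\leq0$. We also ask that $b'\neq0$ wherever $0<b<2-\theta$. Such a function exists because $\int_0 dt/t$ diverges. Put $k=\theta+a(z)b(t)$. Define $g(z,t)=(Lz,\,k(z,t)t)$ near $0$ and $g=L$ elsewhere. The derivative of $g$ along $e$ is $k+atb'\in(0,k]$, so $g$ is a diffeomorphism.

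Near $0$ we have $g(z,t)=(Lz,2t)$. Let $W$ be the set of points whose backward orbit converges to $0$. Extending the linear coordinates to $W$ by the dynamics gives (a). The $E^u$-component of a small displacement is multiplied by $L$ under $g$, and this gives (b).

We claim that $Dg$ contracts $e$ at every point of $\Lambda$. This is clear where $k<1$. Let $t_0>0$ solve $\theta+b(t_0)=1$. If $k\geq1$, then $|t|\leq t_0$. If moreover $|t|=t_0$, then $k=1$, $a=1$ and $tb'<0$, so $e$ is contracted. The remaining set $\{k\geq1,\ |t|<t_0\}$ is backward invariant. Along a backward orbit in it, $z\to0$ and $|t|$ decreases to a fixed point of $t\mapsto k(0,t)t$ in $[0,t_0)$, which must be $0$. So this set lies in $W$, and the claim follows.

By (b), two close orbits in $\Lambda$ are joined at all times by short segments parallel to $e$. By the claim, $g^{-1}$ expands these segments uniformly. This proves (c).
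\end{proof}

We fix $g$ for each $n$ and put $h_n=h(g|\Lambda)$. The following data will be inserted in $W$.

\begin{defi}\label{d.model}
A \emph{model} in $\RR^d$ consists of a smooth function $H$, a smooth vector field $\eta$, a diffeomorphism $\psi$ and a compact set $K$ such that:
\begin{enumerate}
\item[(M1)] $H(y)\to+\infty$ as $|y|\to\infty$, and $\eta(y)=y$ outside a compact set. Moreover $\psi=\psi_1$ for a compactly supported smooth isotopy $\psi_s$ with $\psi_0=\mathrm{id}$.
\item[(M2)] $H\circ\psi=H$ and $\psi(K)=K$. On $K$ the field $\eta$ vanishes and $H$ is a positive constant.
\item[(M3)] $dH(\eta)\geq0$ everywhere, and $dH(\eta)>0$ on $\{H\geq0\}\setminus K$.
\end{enumerate}
We write $D=\{H\leq0\}$.
\end{defi}

From now until the end of Section \ref{s.glue} we fix a model and an odd integer $n\geq2d+3$. In the coordinates of Lemma \ref{l.DA}(a), write $z=(y,w)\in\RR^d\times\RR^{n-1-d}$ and put $\hat H(z)=H(y)+|w|^2$.

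Let $\chi$ be smooth and non-decreasing, with $\chi(s)=s$ for $s\leq1/2$ and $\chi(s)=1$ for $s\geq2$. Let $\varrho(w)\in[0,1]$ be compactly supported and equal to $1$ where $|w|^2\leq2+|\min H|$. Define
$$\Psi_s(y,w)=(\psi_{s\varrho(w)}(y),w),\qquad \Psi=\Psi_1 .$$
Then $\Psi$ preserves $\chi\circ\hat H$. Indeed, it preserves $\hat H$ where $\varrho(w)=1$, and $\chi\circ\hat H=1$ elsewhere.

Choose $R>1$ so that for $|z|\geq R-1$ we have $\Psi_s(z)=z$, $\hat H(z)\geq2$ and $\langle(\eta(y),w),z\rangle>0$. Let $\zeta$ be a vector field equal to $(\eta(y),w)$ for $|z|\leq R$, to $Bz$ for $|z|\geq2R$, and to a convex combination of the two in between. Consider the sets
$$P=\{|z|\leq3R,\ t^2\leq\chi(\hat H(z))\},\qquad C=P\cap\{|z|\leq R\},\qquad O=\TT^n\setminus\{|z|<3R,\ |t|<4\}.$$
The set $P\cup O$ has corners along $\{|z|=3R,\ |t|\in\{1,4\}\}$. Let $U$ be obtained by enlarging it slightly there so as to round them, and put $\Sigma=\partial U\subset W$. We identify $K$ with $K\times\{0\}\times\{0\}\subset\operatorname{int}C$.

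Let $c(z,t)$ be a smooth function equal to $-1$ on $\{|z|\leq4R,\ |t|\leq2\}$ and to $\log2$ outside the box $\{|z|\leq5R,\ |t|\leq3\}$. Define a vector field on $U\cap W$ by
$$\xi=(\zeta(z),\,ct)\ \text{ if }|t|\leq2,\qquad \xi=(Bz,\,ct)\ \text{ if }|t|\geq2 .$$
The two formulas agree near $U\cap\{|t|=2\}$, where $|z|>2R$.

The field $\xi$ points strictly into $U$ along $\Sigma$. This is clear on the faces $|z|=3R$ and $|t|=4$. On the face $t^2=\chi(\hat H)$, the derivative of $\chi(\hat H)-t^2$ along $\xi$ is
$$\chi'(\hat H)\,\big(dH(\eta)+2|w|^2\big)+2t^2 .$$
This is positive if $t\neq0$. If $t=0$, then $\hat H=0$ and $\chi'(\hat H)=1$, and either $w\neq0$ or $H(y)=0$. So it is positive in this case too, by (M2) and (M3). On the rounded corners the conormal is a positive combination of those of the two adjacent faces. In particular $\Sigma$ is smooth.

Let $m\colon U\to U$ be the diffeomorphism equal to $(\Psi(z),t)$ on $P$ and to the identity elsewhere. Take a smooth function $a\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Define a smooth family of fields $\xi^\tau$, $\tau\in\RR$, by
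$$\xi^\tau=(1-a(\tau))\,\xi+a(\tau)\,m^*\xi\quad(0\leq\tau\leq1),\qquad \xi^{\tau+1}=m^*\xi^\tau .$$
Every pull-back of $\xi$ by a power of $m$ has the following properties, and hence so does every $\xi^\tau$.
\begin{enumerate}
\item[(P1)] $\xi^\tau$ points strictly into $U$ along $\Sigma$. Outside $C$ we have $\xi^\tau=\xi$ and $m=\mathrm{id}$.
\item[(P2)] The $z$-component of $\xi^\tau$ is locally independent of $t$, and $Dm\,\partial_t=\partial_t$.
\item[(P3)] In $C$ the equations of $\xi^\tau$ include $\dot w=w$ and $\dot t=-t$, and $m$ preserves $w$ and $t$.
\item[(P4)] On $C\cap\{w=0\}$ the map $m$ preserves $H$. There $dH(\xi^\tau)>0$ if $y\notin K$, and $\dot y=0$ if $y\in K$.
\end{enumerate}

Let $\Phi_a^b$, $a\leq b$, be the flow of $\xi^\tau$ from time $a$ to time $b$. Then $\Phi_{a-1}^{b-1}\circ m=m\circ\Phi_a^b$. Define
$$F_-=\Phi_{-1}^0\circ m\ \text{ on }U\cap W,\qquad F_-=g\ \text{ on }\Lambda .$$
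Outside the box we have $F_-=g$. So $F_-$ is a smooth embedding of $U$ into its interior, and $F_-^j=\Phi_{-j}^0\circ m^j$ on $U\cap W$. By (P2) it preserves the line field $\RR e$.

The pair $(m^{-1},\xi^{-\tau})$ satisfies the same relation and the same properties (P1)--(P4). Denote its flow by $\bar\Phi_a^b$, and let $F_+=\bar\Phi_{-1}^0\circ m^{-1}$ be the corresponding embedding, again extended by $g$. On $K$ we have $F_-=\psi$ and $F_+=\psi^{-1}$. Put $\cA_\pm=\bigcap_{j\geq0}F_\pm^j(U)$.

\begin{lemma}\label{l.orbits}
The following hold for $F_-$ and for $F_+$.
\begin{enumerate}
\item[(a)] The set $U\setminus C$ is forward invariant, both under the map and under its flow, and its points have their $\omega$-limit sets in $\Lambda$.
\item[(b)] If $x\in\cA_\pm\setminus\Lambda$, then $F_\pm^{-j}(x)\in C\cap\{t=0\}$ for all large $j$.
\item[(c)] A point whose whole orbit lies in $C$ belongs to $K$. A point whose forward orbit lies in $C$ has $w=0$, and its $\omega$-limit set lies in $K$.
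\end{enumerate}
\end{lemma}

\begin{proof}
At a point of $(U\cap W)\setminus C$, either $|z|>R$ and $|z|$ grows along the flow, or $|t|\geq4$ and $|t|$ grows. In both cases the growth is at a definite exponential rate. So the trajectory stays out of $C$ and leaves every compact subset of $W$. This proves (a).

Suppose that a trajectory stayed in $(U\cap W)\setminus C$ for all negative times. Going backwards it would reach the region $\{|z|\leq R,\ |t|\geq4\}$. There $|t|$ decays exponentially in backward time, so the trajectory would leave $U$. Hence in (b) the backward trajectory meets $C$, and by (a) it lies in $C$ at all earlier times. Then (P3) forces $t=0$.

If a forward orbit stays in $C$, then $w=0$ by (P3). If the whole orbit stays in $C$, then also $t=0$. By (P4), the map then does not decrease $H$, and it increases $H$ strictly outside $K$. So both limit sets of the orbit lie in $K$. Since $H$ is constant on $K$, it is constant along the orbit, and the orbit lies in $K$. Applying this to the points of an $\omega$-limit set completes the proof of (c).
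\end{proof}

\section{Suspensions}\label{s.susp}

We now show that the wandering parts of $F_-$ and $F_+$ have the same orbit space, namely the suspension manifold of $m|\Sigma$. Put
$$T(\sigma,\tau)=(m(\sigma),\tau+1),\qquad V=(\Sigma\times\RR)/\langle T\rangle .$$
Thus $V$ is a closed $n$-manifold. Define
$$\kappa_-(\sigma,\tau)=\Phi_{-\tau}^0(\sigma)\quad(\tau\geq0),\qquad \kappa_+(\sigma,\tau)=\bar\Phi_{\tau}^0(\sigma)\quad(\tau\leq0).$$
A point of $U$ lies outside $\cA_\pm$ exactly when its backward trajectory reaches $\Sigma$. By (P1), $\kappa_\pm$ is therefore a diffeomorphism onto $U\setminus\cA_\pm$. The commutation relation gives
$$F_-\circ\kappa_-=\kappa_-\circ T,\qquad F_+\circ\kappa_+=\kappa_+\circ T^{-1}.$$

Let $M_\pm$ be the open manifold obtained by gluing $U$ and $\Sigma\times\RR$ along $\kappa_\pm$. As a set, $M_\pm=\cA_\pm\sqcup(\Sigma\times\RR)$. The map $F_-$ extends by $T$ to a diffeomorphism of $M_-$, and $F_+$ extends by $T^{-1}$ to a diffeomorphism of $M_+$. We write $\Lambda_\pm$ and $K_\pm$ for the copies of $\Lambda$ and $K$ in $M_\pm$.

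Next we express the invariant line fields in these coordinates. For $(\sigma,\tau)\in\Sigma\times\RR$, consider the isomorphism and the reflection
$$I\colon T_\sigma\Sigma\oplus\RR\to\RR^n,\quad I(v,r)=v+r\,\xi^{-\tau}(\sigma),\qquad\qquad \rho(v,r)=(v,-r).$$
We have $I\circ DT=Dm\circ I$ and $Dm\,\partial_t=\partial_t$. So
$$X=I^{-1}(\partial_t)\qquad\text{and}\qquad Y=\rho X$$
are $T$-invariant non-singular vector fields, and we also regard them as fields on $V$. Differentiating the definitions gives
$$D\kappa_-=D\Phi_{-\tau}^0\circ I,\qquad D\kappa_+=D\bar\Phi_\tau^0\circ I\circ\rho .$$
By (P2), both $D\kappa_-X$ and $D\kappa_+Y$ are multiples of $e$. Hence $e$ and $X$ span a smooth $F_-$-invariant line field on $M_-$, and $e$ and $Y$ span a smooth $F_+$-invariant line field on $M_+$. We call their integral curves \emph{leaves}.

\begin{lemma}\label{l.formal}
On $V$, the field $Y$ is homotopic through non-singular fields to a field that is everywhere linearly independent of $X$.
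\end{lemma}

\begin{proof}
For $\sigma=(z,t)\in\Sigma$ and $s\in[0,1]$, let $G_s(\sigma)$ be the derivative of $\Psi_s\times\mathrm{id}$ if $\sigma\in P$, and the identity matrix otherwise. This is a continuous family of invertible matrices fixing $\partial_t$, with $G_0=\mathrm{id}$ and $G_1=Dm$. For $0\leq\tau\leq1$ put
$$J=G_\tau(m^{-1}\sigma)^{-1}\circ I .$$
Along $\tau=0$ we have $J\circ DT=J$. So $J$ is a continuous trivialization of $TV$, and in it $X$ is the constant field $\partial_t$.

In this trivialization $\rho$ becomes $v\mapsto v-2\alpha(v)u$, where $\alpha$ is a field of covectors, $u$ is a field of vectors and $\alpha(u)=1$. Deform $u$ linearly, keeping $\alpha(u)=1$, until it is orthogonal to $\ker\alpha$. All the intermediate maps are involutions. So $Y$ is homotopic to $q\circ\nu$, where $\nu\colon V\to S^{n-1}$ is the unit vector dual to $\alpha$ and
$$q\colon S^{n-1}\to S^{n-1},\qquad q(\nu)=\partial_t-2\langle\nu,\partial_t\rangle\,\nu .$$
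We have $q(-\nu)=q(\nu)$. Since $n$ is odd, the antipodal map of $S^{n-1}$ has degree $-1$. Hence $q$ has degree zero and is null-homotopic. Therefore $Y$ is homotopic to a constant field orthogonal to $\partial_t$.
\end{proof}

Finally we locate the stable sets of $K_\pm$. Put
$$\Sigma_0=\Sigma\cap C\cap\{w=0\},\qquad \Sigma_1=\Sigma\cap\{w=0,\ |z|<2R,\ |t|<2\}.$$
The set $\Sigma_1$ is an open part of the regular hypersurface $t^2=\chi(H(y))$ of $\RR^d\times\RR$. So it is a $d$-manifold, and it contains the compact set $\Sigma_0$. Both sets are $m$-invariant. Let $Z\subset S\subset V$ be the images of $\Sigma_0\times\RR$ and $\Sigma_1\times\RR$. Then $Z$ is compact and $S$ is a submanifold of dimension $d+1$. By Lemma \ref{l.orbits}(a),(c) and (P3),
\begin{equation}\label{e.stable}
\text{a point of }\Sigma\times\RR\subset M_\pm\text{ whose $F_\pm$-orbit accumulates on }K_\pm\text{ lies in }\Sigma_0\times\RR .
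\end{equation}

\section{Pairs of line fields}\label{s.pairs}

In this section we turn the homotopy of Lemma \ref{l.formal} into an isotopy of $V$. The tool is the fundamental lemma of convex integration. It is due to Gromov \cite[\S2.4]{Gr}, and the smooth relative form below can be found in \cite{DMN}.

\begin{lemma}\label{l.loops}
Let $Q$ be an open ball in $\RR^n$ and let $\Omega\subset Q\times\RR^n$ be open, with fibres $\Omega_x$. Let $u,v\colon Q\to\RR^n$ be smooth maps that agree outside a compact set. Suppose that, for each $x$, we have $v(x)\in\Omega_x$ and $u(x)$ lies in the convex hull of the component of $\Omega_x$ containing $v(x)$. Then there is a smooth family of loops $\gamma_x\colon\RR/\ZZ\to\Omega_x$ with $\int_0^1\gamma_x=u(x)$, which are constant for $x$ outside a compact set.
\end{lemma}

\begin{lemma}\label{l.hprinciple}
Let $X$ and $Y$ be smooth non-singular fields on a closed manifold $V$ of dimension at least $3$. Suppose that $Y$ is homotopic through non-singular fields to a field everywhere independent of $X$. Then $\varphi_*Y$ is everywhere independent of $X$ for some diffeomorphism $\varphi$ isotopic to the identity.
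\end{lemma}

\begin{proof}
We may take the homotopy $Y_s$ smooth. Cover $V$ by finitely many small coordinate balls and subdivide $[0,1]$ finely. We can do this so that, for each ball and each subinterval, some linear coordinate $x_1$ of the ball satisfies $dx_1(Y_s)>0$ throughout.

Using a partition of unity, advance the parameter $s$ across each subinterval one ball at a time. This produces fields $Y=Y^0,Y^1,\dots,Y^r$, where $Y^r$ is independent of $X$. Two consecutive fields agree outside a compact subset of a ball, and on that ball $dx_1$ is positive on both.

It suffices to prove the following claim. \emph{If $u,v$ are consecutive fields and $v$ is independent of a non-singular field $X'$, then $\varphi'_*u$ is independent of $X'$ for some $\varphi'$ isotopic to the identity.} Indeed, suppose that $\varphi_*Y^{i+1}$ is independent of $X$. The claim with $X'=\varphi^*X$ shows that $(\varphi\circ\varphi')_*Y^i$ is independent of $X$, and the lemma follows by downward induction.

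To prove the claim, work in the ball $Q$ in question. Divide $u$ and $v$ by the function $dx_1(u)$, so that $dx_1(u)=1$. Let
$$\Omega_x=\{p\in\RR^n:\ dx_1(p)>0\}\setminus\RR X'(x).$$
This set contains $v(x)$. It is connected, because the dimension is at least $3$, and its convex hull is the whole half-space. Take loops $\gamma_x$ from Lemma \ref{l.loops}, and put
$$\Gamma(x,s)=\int_0^s\big(\gamma_x(s')-u(x)\big)\,ds',\qquad \varphi^{a}(x)=x+\frac aN\,\Gamma(x,Nx_1)\quad(0\leq a\leq1).$$
The function $\Gamma$ is periodic in $s$ and compactly supported in $x$. So $\varphi^a$ extends by the identity to $V$. As $N\to\infty$ we have, uniformly, $\varphi^a(x)=x+O(1/N)$ and
$$D\varphi^a(x)=\mathrm{id}+a\,\big(\gamma_x(Nx_1)-u(x)\big)\otimes dx_1+O(1/N).$$
The main term has determinant $1-a+a\,dx_1(\gamma_x(Nx_1))$, which is bounded below by a positive constant. For large $N$ the maps $\varphi^a$ are therefore local diffeomorphisms. Since $\varphi^0=\mathrm{id}$, they form an isotopy.

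Finally, $D\varphi^1(x)u(x)=\gamma_x(Nx_1)+O(1/N)$. By compactness, for large $N$ this vector is not a multiple of $X'(\varphi^1(x))$ at any point of the support of $\Gamma$. Off that support, $\varphi^1$ is the identity and $u(x)=\gamma_x\in\Omega_x$. Outside $Q$ we have $u=v$. So $\varphi'=\varphi^1$ proves the claim.
\end{proof}

\begin{prop}\label{p.position}
With the notation of Section \ref{s.susp}, there is a diffeomorphism $\varphi$ of $V$, isotopic to the identity, such that:
\begin{enumerate}
\item[(i)] $X$ and $\varphi_*Y$ are everywhere independent;
\item[(ii)] $\varphi_*Y$ is not tangent to $S$ at any point of $Z$;
\item[(iii)] $X$ is not tangent to $\varphi(S)$ at any point of $\varphi(Z)$;
\item[(iv)] $Z\cap\varphi(Z)=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
Lemmas \ref{l.formal} and \ref{l.hprinciple} give (i). All four conditions are $C^1$-open, since $Z$ is compact. So it is enough to show that (ii), (iii) and (iv) are dense.

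Among injective $1$-jets of maps $S\to V$, those whose image contains $X$ form a submanifold of codimension $n-(d+1)$. This is larger than $\dim S=d+1$, because $n\geq2d+3$. By Thom's transversality theorem, a small perturbation of $\varphi|S$ near $Z$ avoids these jets over $Z$, and it extends to a small perturbation of $\varphi$. This gives (iii). The same argument applied to $\varphi^{-1}$ and $Y$ gives (ii). Finally, (iv) follows from general position, as $2\dim S<n$.
\end{proof}

\section{Expansivity of the glued diffeomorphism}\label{s.glue}

Lifting the isotopy of Proposition \ref{p.position}, we obtain a diffeomorphism $\tilde\varphi$ of $\Sigma\times\RR$ that covers $\varphi$ and commutes with $T$. Let $M$ be obtained from $M_-\sqcup M_+$ by identifying each $p\in\Sigma\times\RR\subset M_+$ with $\tilde\varphi(p)\in\Sigma\times\RR\subset M_-$. The maps $F_-$ and $F_+^{-1}$ fit together to a $C^\infty$ diffeomorphism $F$ of $M$. On $M_-\cap M_+$ we use the coordinates coming from $M_-$.

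\begin{lemma}\label{l.double}
$M$ is diffeomorphic to the double of $U$, by a map that is the identity on $U\subset M_-$. Every $F$-invariant probability measure is supported on $\Lambda_-\cup K_-\cup K_+\cup\Lambda_+$. The restriction of $F$ to $K_\pm$ is $\psi|K$, and its restrictions to $\Lambda_-$ and $\Lambda_+$ are $g$ and $g^{-1}$.
\end{lemma}

\begin{proof}
Gluing by the identity instead of $\tilde\varphi$ gives the double. The lifted isotopy is generated by a $T$-invariant time-dependent field. Multiply this field by a function of $\tau$ equal to $0$ for $\tau\geq0$ and to $1$ for $\tau\leq-1$. We obtain a diffeomorphism of $\Sigma\times\RR$ equal to the identity for $\tau\geq0$ and to $\tilde\varphi$ for very negative $\tau$. It extends to a diffeomorphism from the double to $M$.

By Lemma \ref{l.orbits}, the $\omega$-limit set of a point of $M_-$ lies in $\Lambda_-$ or in $K_-$. Likewise, the $\alpha$-limit set of a point of $M_+$ lies in $\Lambda_+$ or in $K_+$. The statement on measures follows from Poincar\'e recurrence. The last statement holds by construction.
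\end{proof}

Fix a Riemannian metric on $M$. We shall later collapse $K_-$ and $K_+$ to points, so we need a notion of closeness that ignores distances inside them.

\begin{defi}
Two points of $M$ are \emph{$\delta$-near} if their distance is at most $\delta$, or both are within $\delta$ of $K_-$, or both are within $\delta$ of $K_+$.
\end{defi}

\begin{lemma}\label{l.onesided}
Let $N\subset M_-$ be compact with $F(N)\subset N$, and let $\epsilon>0$. For all small $\delta$ the following holds. If $x,x'\in N$ and $F^jx,F^jx'$ are $\delta$-near for every $j\geq0$, then one of the following occurs:
\begin{enumerate}
\item[(a)] both $\omega$-limit sets lie in $K_-$;
\item[(b)] for every $j\geq0$, the points $F^jx$ and $F^jx'$ are joined by a segment of leaf of $M_-$ of length at most $\epsilon$.
\end{enumerate}
The same statement holds for $M_+$, $K_+$ and $F^{-1}$.
\end{lemma}

\begin{proof}
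Let $\ell\geq1$ be a Lipschitz constant for $F^{-1}$. We may decrease $\epsilon$ so that two things hold for segments of leaf of length at most $\ell\epsilon$ that start in $N$. First, the length of such a segment is at most twice the distance between its ends. Second, if it starts within $\epsilon$ of $K_-$, then it stays in $C$ and so is parallel to the $t$-axis.

Take $\delta$ much smaller than $\epsilon$, $\dist(N,K_+)$ and $\dist(\Lambda_-,K_-)$. If (a) fails, then both $\omega$-limit sets lie in $\Lambda_-$. For large $j$ the two orbits are then orbits of $g$ at distance at most $\delta$. By Lemma \ref{l.DA}(b), the conclusion in (b) holds for all large $j$.

Suppose it holds for $j+1$. Then $F^jx$ and $F^jx'$ are joined by a segment of leaf of length at most $\ell\epsilon$. If their distance is at most $\delta$, this segment has length at most $2\delta$. Otherwise both points are within $\delta$ of $K_-\subset\{t=0\}$. The segment is then parallel to the $t$-axis and both its ends have $|t|=O(\delta)$, so its length is $O(\delta)$. In either case the length is at most $\epsilon$, and (b) follows by downward induction.
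\end{proof}

\begin{thm}\label{t.relative}
There is $\delta>0$ with the following property. If $F^jx$ and $F^jx'$ are $\delta$-near for all $j\in\ZZ$, then $x=x'$, or $x,x'\in K_-$, or $x,x'\in K_+$.
\end{thm}

\begin{proof}
We distinguish two cases.

\textbf{Case 1:} one of the points lies in $\cA_-\cup\cA_+$. By symmetry we may suppose that $x\in\cA_-$. The compact invariant set $\cA_-$ contains $K_-$ and lies in the interior of $U$. So for small $\delta$ the whole orbit of $x'$ stays in $U$, that is, $x'\in\cA_-$. Apply Lemma \ref{l.onesided}, with $N=U$ and $\epsilon<\dist(\cA_-,\Sigma)$, to all iterates of the pair.

If alternative (a) holds, then both orbits lie entirely in $C$, by Lemma \ref{l.orbits}(a). Hence $x,x'\in K_-$ by Lemma \ref{l.orbits}(c).

Otherwise all iterates of the pair are joined by segments of leaf of length at most $\epsilon$, and these segments lie in $U$. If both points are in $\Lambda_-$, then $x=x'$ by Lemma \ref{l.DA}(c). If exactly one is in $\Lambda_-$, the backward orbit of the other enters $C$ by Lemma \ref{l.orbits}(b), which is impossible for small $\delta$. If neither is in $\Lambda_-$, then for large $j$ both $F^{-j}x$ and $F^{-j}x'$ lie in $C\cap\{t=0\}$. They are joined by a segment in $U$ parallel to the $t$-axis, so they coincide.

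\textbf{Case 2:} both points lie in $\Sigma\times\RR$. Suppose that there are pairs $x_i\neq x_i'$ of this kind whose orbits are $\delta_i$-near, with $\delta_i\to0$. After iterating, we may assume that $x_i\in\Sigma\times[0,1]$. This compact set is disjoint from $K_\pm$, so $\dist(x_i,x_i')\to0$. Pass to a subsequence along which both points converge to some $p$, and the unit vectors from $x_i$ to $x_i'$, taken in a chart, converge to some $v\neq0$. Regard $p$ and $v$ as lying in $V$ and $TV$.

Apply Lemma \ref{l.onesided} and \eqref{e.stable} to the forward orbits. After passing to a further subsequence, we get
$$v\in\RR X(p),\qquad\text{or}\qquad p\in Z\ \text{ and }\ v\in T_pS .$$
Applying them to the backward orbits, we get
$$v\in\RR\,\varphi_*Y(p),\qquad\text{or}\qquad p\in\varphi(Z)\ \text{ and }\ v\in T_p\,\varphi(S).$$
The four possible combinations are excluded by the four items of Proposition \ref{p.position}.
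\end{proof}

It remains to find the model in the homology of $M$. Note that $F(O)\subset O$, where $O\subset U\subset M_-$.

\begin{lemma}\label{l.homology}
There is an isomorphism $H_j(U,O)\cong\tilde H^{n-2-j}(D)$ under which $F_*$ corresponds to $(\psi^{-1})^*$. For $j<n$, every eigenvalue of $F_*$ on $H_j(U,O)$ is an eigenvalue of $F_*$ on $H_j(M)$.
\end{lemma}

\begin{proof}
By excision, $H_j(U,O)=H_j(U\cap W,O\cap W)$. On the latter pair the flow gives a homotopy from $F$ to $m$. Now retract the rounded corners, excise the rest of $O$, and let $t\to0$. This identifies the group, $m$-equivariantly, with
$$H_j\big(\{|z|\leq3R,\ \hat H\geq0\},\ \{|z|=3R\}\big)=\tilde H_j\big(S^{n-1}\setminus\{\hat H<0\}\big),$$
where $S^{n-1}$ is the ball $\{|z|\leq3R\}$ with its boundary collapsed to a point.

Zero is a regular value of $\hat H$, by (M2) and (M3). The set $\{\hat H\leq0\}$ retracts equivariantly onto $D$ by letting $w\to0$. Since $\Psi$ preserves orientation, Alexander duality gives the first assertion.

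The set $O$ is a torus minus an open ball, so $H_{j-1}(O)\to H_{j-1}(\TT^n)$ is injective. This map factors through $H_{j-1}(U)$. Hence the connecting homomorphism of the pair vanishes, and $H_j(U)\to H_j(U,O)$ is onto. Finally, $U$ is a retract of its double, so $H_j(U)\to H_j(M)$ is injective by Lemma \ref{l.double}. Both maps commute with $F_*$.
\end{proof}

\section{Entropy for expansive homeomorphisms and flows}\label{s.entropy}

We first sketch the proof of Theorem \ref{t.A}. We choose a model in which $D$ has the homotopy type of a punctured torus, $\psi$ acts on it by a hyperbolic matrix, and $K$ is a ball. The diffeomorphism $F$ then has a large eigenvalue on homology. It also has large entropy, as Yomdin's theorem requires, but all the excess entropy lives in the two balls $K_\pm$. Collapsing these balls changes neither the manifold nor the action on homology. It removes the excess entropy, and by Theorem \ref{t.relative} it makes the map expansive.

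\begin{lemma}\label{l.model}
There is a model in $\RR^4$ in which $K$ is the closed unit ball, $D$ is homotopy equivalent to a once-punctured torus, and $\psi$ acts on $H_1(D)$ with eigenvalues $\lambda$ and $\lambda^{-1}$.
\end{lemma}

\begin{proof}
The exterior of the figure-eight knot in $S^3$ fibres over the circle. The fibre $\Pi$ is a torus with one hole. The monodromy is the identity on a collar of $\partial\Pi$, and it acts on $H_1(\Pi)$ with eigenvalues $\lambda^{\pm1}$. The suspension flow of the monodromy extends over a tubular neighbourhood of the knot as a rotation around the knot. Call the resulting flow on $S^3$ $\psi_s^\circ$. Its time-one map preserves each fibre and acts on it by the monodromy.

Let $\beta_1\colon\Pi\to[0,1]$ vanish near $\partial\Pi$, equal $1$ outside the collar, and depend monotonically on the collar coordinate. Let $\beta_2$ be a bump function on the base circle with maximum $1$. Choose both with non-zero derivative wherever their value lies in $(0,1)$. Then $\beta=\beta_1\beta_2$ extends by zero to a smooth $\psi_1^\circ$-invariant function on $S^3$. We have $d\beta\neq0$ on $\{0<\beta<1\}$, and $\{\beta\geq1/2\}$ is homotopy equivalent to $\Pi$.

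Let $u(r)$ be smooth and zero outside $(1,3)$, with $u'>0$ on $(1,2)$, $u'<0$ on $(2,3)$, $u(3/2)=1$ and $u(2)=2$. Let $a(r)$ be smooth, with $a=1+u/2$ on $[0,3/2]$, $a'>0$ on $(1,\infty)$ and $a=r^2/2$ for large $r$. Let $b(r)$ be smooth, equal to $1$ on $[1,3]$ and to $0$ outside $[1/2,4]$. In polar coordinates $y=r\omega$, $\omega\in S^3$, define
$$H(y)=a(r)\big(1-\beta(\omega)u(r)\big),\qquad \eta=\nabla H,\qquad \psi_s(y)=r\,\psi^\circ_{sb(r)}(\omega).$$
Conditions (M1) and (M2) are immediate, with $H=1$ on the unit ball $K$.

For (M3) we must show that $H$ has no critical point with $r>1$ and $\beta u\leq1$. If $r\geq3$ or $\beta=0$, then $\partial_rH=a'>0$. If $1<r<3$ and $0<\beta<1$, then the derivative of $H$ in $\omega$ is non-zero. There remains the case $\beta=1$ and $u\leq1$. Then either $1<r\leq3/2$ and $\partial_rH=-u'\,(\tfrac12+u)<0$, or $2<r<3$ and $\partial_rH=a'(1-u)-au'>0$.

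Finally, $D=\{\beta u\geq1\}$ retracts radially, and $\psi$-equivariantly, onto $\{r=2,\ \beta\geq1/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
Take the model of Lemma \ref{l.model} with $\psi$ replaced by $\psi^k$. Here $d=4$, so every odd $n\geq11$ is allowed. The block $U$ can be chosen independently of $k$. By Lemma \ref{l.double}, all the resulting diffeomorphisms $F$ act on the same manifold $M$, the double of $U$.

Each of $K_\pm$ is a standard $4$-disc in a chart, so it is the intersection of a nested sequence of smooth closed $n$-balls. Squeezing these balls successively, as in \cite{Br}, gives a continuous map $\pi\colon M\to M$ with the following properties. It collapses $K_\pm$ to points $p_\pm$, and it restricts to a diffeomorphism from $M\setminus(K_-\cup K_+)$ onto $M\setminus\{p_-,p_+\}$. It is supported in two small neighbourhoods of the discs, and it is homotopic to the identity by a homotopy supported there.

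Since $K_\pm$ are invariant, there is a unique homeomorphism $f=f_k$ with
$$f\circ\pi=\pi\circ F .$$
It fixes $p_\pm$ and is a $C^\infty$ diffeomorphism elsewhere.

Let $\delta$ be given by Theorem \ref{t.relative}. By compactness there is $\delta'>0$ such that $x$ and $x'$ are $\delta$-near whenever $\dist(\pi x,\pi x')\leq\delta'$. So if the $f$-orbits of $\pi x$ and $\pi x'$ stay $\delta'$-close, Theorem \ref{t.relative} gives $\pi x=\pi x'$. Thus $f$ is expansive.

(1) As in Lemma \ref{l.double}, every $f$-invariant probability measure is supported on $\Lambda_-\cup\Lambda_+\cup\{p_-,p_+\}$. The variational principle gives $h(f)=h_n$. Since $\pi$ is homotopic to the identity, $f_*=F_*$. By Lemmas \ref{l.homology} and \ref{l.model}, the group $H_j(U,O)$ vanishes for $j\neq n-3$, and $H_{n-3}(U,O)$ is two-dimensional with eigenvalues $\lambda^{\pm k}$. So $\lambda^k$ is an eigenvalue of $f_*$ on $H_{n-3}(M)$.

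(2) The map $f$ sends $U$ and $O$ into themselves. The periodic points of $f$ in $O$ lie in $\Lambda_-\subset\operatorname{int}O$. The only other periodic point in $U$ is $p_-$. Apply the Lefschetz--Hopf theorem to $f^j|U$ and to $f^j|O$, and subtract. We obtain
$$\ind(f^j,p_-)=(-1)^{n-3}\operatorname{tr}\big(f_*^j\,|\,H_{n-3}(U,O)\big)=\lambda^{kj}+\lambda^{-kj}.$$
Shub and Sullivan \cite{SS} proved that if a fixed point of a $C^1$ map is an isolated fixed point of every iterate, then its sequence of indices is bounded. The index is invariant under local topological conjugacy. So even the germ of $f$ at $p_-$ is not conjugate to a $C^1$ germ.

(3) The suspension of $f$ under the constant function $1$ has no fixed points and has entropy $h(f)$. It is expansive because $f$ is \cite{BW}. An orbit equivalence with a $C^1$ flow would conjugate the germ of $f$ at $p_-$ to the Poincar\'e map of a closed orbit of that flow, or to the inverse of this map. We have just seen that this is impossible.
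\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
The given subshift is conjugate to a compact invariant subset $K_0$ of a horseshoe of a diffeomorphism $\psi_1^\circ$ of $S^2$, where $\psi_s^\circ$ is an isotopy starting at the identity. In $\RR^3$ put $K=2K_0$ and
$$H(y)=|y|^2-1,\qquad \eta(y)=\phi(y)\,y,\qquad \psi_s(r\omega)=r\,\psi^\circ_{sb(r)}(\omega).$$
Here $b$ is supported in $(1,3)$ with $b(2)=1$. The smooth function $\phi\geq0$ vanishes exactly on $K$ and equals $1$ for $|y|\geq3$. This is a model with $d=3$, so every odd $n\geq9$ is allowed. The block $U$, and hence its double $M'$, can be chosen independently of the subshift.

Let $F$ be the resulting $C^\infty$ diffeomorphism of $M'$. By Theorem \ref{t.relative}, two distinct orbits that stay sufficiently close must both lie in $K_-$ or both lie in $K_+$. Since subshifts are expansive, $F$ is expansive. The description of the invariant measures is Lemma \ref{l.double}.

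Given $h>h_n$, choose a minimal and uniquely ergodic subshift of entropy $h$, which exists by \cite{Gri}. Then $h(F)=h$, and every ergodic measure of $F$ has entropy either equal to $h$ or at most $h_n$. The subshift has no periodic points, so all periodic points of $F$ lie in $\Lambda_-\cup\Lambda_+$. For an expansive homeomorphism the growth rate of periodic points is at most the entropy \cite[Theorem 8.16]{Wa}. Hence this rate is at most $h_n$.
\end{proof}

\end{document}
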